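# The Pál–Bohr theorem holds with a $C^1$ diffeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous function $f$ on the circle has a uniformly convergent Fourier series after composition with a suitable $C^1$ diffeomorphism. The diffeomorphism can be arbitrarily $C^1$-close to the identity, and its derivative can have the same modulus of continuity as $f$. Kozma and Olevskiĭ, solving a problem of Luzin, obtained an absolutely continuous homeomorphism and asked whether a Lipschitz one exists. We also determine exactly which moduli of continuity of the derivative can be achieved on each class $H^\omega\cap V_p[\nu]$, and we prove a sharp bi-Lipschitz theorem for bounded measurable functions.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$, and let $S_nf$ be the $n$th Fourier partial sum of $f$.

A *modulus of continuity* is a continuous, nondecreasing, subadditive function on $[0,\infty)$ that vanishes exactly at $0$. We write $\omega(f,\delta)=\sup_{|x-y|\le\delta}|f(x)-f(y)|$, and $f\in H^\omega$ if $\omega(f,\delta)=O(\omega(\delta))$.

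The *modulus of $p$-variation* [3], for $1\le p<\infty$, is
$$v_p(k,f)=\sup\Big(\sum_{i=1}^k|f(y_i)-f(x_i)|^p\Big)^{1/p},$$
where the supremum is over $k$ nonoverlapping arcs $[x_i,y_i]$. We write $f\in V_p[\nu]$ if $v_p(k,f)=O(\nu(k))$. Throughout, $\nu(0)=0<\nu(1)$, and $\nu^p$ is nondecreasing and concave.

### Known results

Esslamzadeh, Goodarzi, Hormozi and Lind [3, Theorem 5.2] extended a theorem of Chanturiya [2] from $p=1$ to all $p$. Under mild nondegeneracy assumptions, they showed that all functions in $H^\omega\cap V_p[\nu]$ have uniformly convergent Fourier series if and only if
$$\sum_{k\le n}\frac1k\min\Big\{\omega(1/n),\frac{\nu(k)}{k^{1/p}}\Big\}\longrightarrow0. \tag{1}$$

When (1) fails, one can try to restore convergence by a change of variable.

* Pál [9] and Bohr [1] proved that for every real $f\in C(\mathbb T)$ there is a homeomorphism $h$ such that the Fourier series of $f\circ h$ converges uniformly. Other constructions are due to Saakyan [10] and to Kahane and Katznelson [4], who also treated complex functions. These homeomorphisms are in general singular.
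* Luzin asked whether $h$ can be absolutely continuous. Kozma and Olevskiĭ [5] proved that it can, and that one can have $h'\in L^q$ for any prescribed $q<\infty$. To my knowledge this is the best previous positive result.
* An example of Kahane and Katznelson [4, Exemple 5], as stated in [6, Theorem 5], shows that $h$ cannot in general be a $C^{1+\alpha}$ diffeomorphism with $\alpha>0$.

Kozma and Olevskiĭ ask in [5, §1], and again in [6, §7, Problem 1], whether $h$ can be Lipschitz.

### New results

We answer this question affirmatively, and show that $h$ can even be a $C^1$ diffeomorphism. The letters $C$ and $c$ denote positive absolute constants unless stated otherwise.

**Theorem 1.** *Let $f:\mathbb T\to\mathbb C$ be continuous and nonconstant, normalized by $\omega(f,1)=1$, and let $0<\varepsilon\le\frac12$. There is a $C^1$ diffeomorphism $h$ of $\mathbb T$ with*
$$\|h'-1\|_\infty\le\varepsilon,\qquad \omega(h',\delta)\le\varepsilon\,\omega(f,\delta)\quad(\delta>0),$$
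*such that the Fourier series of $f\circ h$ converges uniformly. More precisely, for all $n\ge1$,*
$$\|f\circ h-S_n(f\circ h)\|_\infty\le C\,\omega(f,1/n)\log\frac1{\varepsilon\,\omega(f,1/n)}.$$

The introduction of the arXiv version of [5] quotes the Kahane–Katznelson example as excluding $C^1$. The later account [6] states it for $C^{1+\alpha}$, and Theorem 1 shows that it cannot extend to $C^1$.

Theorem 1 is a special case of the following estimate. It replaces the upper limit $n$ in (1) by a quantity that may grow arbitrarily slowly.

**Theorem 2.** *Let $\sigma$ be a modulus of continuity with $\sigma(1)=1$, let $0<\varepsilon\le\frac12$, and put $\kappa_n=\varepsilon\sigma(1/n)$. For every $f\in C(\mathbb T)$ there is a $C^1$ diffeomorphism $h$ with*
$$\|h'-1\|_\infty\le\varepsilon,\qquad\omega(h',\delta)\le\varepsilon\sigma(\delta)\quad(\delta>0),\tag{2}$$
*such that for all $n\ge1$ and $1\le p<\infty$,*
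$$\|f\circ h-S_n(f\circ h)\|_\infty\le C\sum_{k\le1/\kappa_n}\frac1k\min\Big\{\omega(f,1/n),\frac{v_p(k,f)}{k^{1/p}}\Big\}+C\kappa_n\|f\|_\infty .$$

Both theorems hold for functions with values in a separable Hilbert space. Applying Theorem 1 to the $\ell^2$-valued function $\big(2^{-i}f_i/(1+\|f_i\|_\infty)\big)_{i\ge1}$ shows that one $C^1$ diffeomorphism works for any countable family $(f_i)$ of continuous functions.

Theorem 2 gives the exact smoothness threshold on every class $H^\omega\cap V_p[\nu]$.

**Theorem 3.** *Let $\omega,\sigma$ be moduli of continuity with $\sigma(1)=1$, and put*
$$\Lambda_n=\sum_{k\le1/\sigma(1/n)}\frac1k\min\Big\{\omega(1/n),\frac{\nu(k)}{k^{1/p}}\Big\}.$$

*(a) If $\Lambda_n\to0$, then for every $f\in H^\omega\cap V_p[\nu]$ there is a $C^1$ diffeomorphism $h$ with $h'\in H^\sigma$ such that the Fourier series of $f\circ h$ converges uniformly.*

*(b) If $\Lambda_n\not\to0$, there is a real $f\in H^\omega\cap V_p[\nu]$ such that the Fourier series of $f\circ h$ fails to converge uniformly for every homeomorphism $h\in C^1$ with $h'\in H^\sigma$.*

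For $\sigma(\delta)=\delta^\alpha$, the condition $\Lambda_n\to0$ is equivalent to (1), by (4) below. For $\nu(k)=k^{1/p}$, the class is all of $H^\omega$, and the criterion becomes
$$\omega(1/n)\log\frac1{\sigma(1/n)}\longrightarrow0.$$
Taking $\omega=1/(2-\log\sigma)$ on $(0,1]$ shows that no modulus of continuity for $h'$ can be prescribed independently of $f$. In this sense the class $C^1$ in Theorem 1 is optimal.

For bounded functions, the right class is bi-Lipschitz.

**Theorem 4.** *(a) Let $f\in L^\infty(\mathbb T)$ and $0<\varepsilon\le\frac12$. There is a bi-Lipschitz homeomorphism $h$ with $\|h'-1\|_\infty\le\varepsilon$ such that*
$$\sup_n\|S_n(f\circ h)\|_\infty\le C\log(1/\varepsilon)\,\|f\|_\infty,$$
*and the Fourier series of $f\circ h$ converges to $f\circ h$ at every Lebesgue point of $f\circ h$.*

*(b) There is an $f$ with $\|f\|_\infty=1$ such that $\sup_n\|S_n(f\circ h)\|_\infty$ is infinite for every $C^1$ diffeomorphism $h$, and is at least $c\log(1/\varepsilon)-C$ for every bi-Lipschitz $h$ with $\|h'-1\|_\infty\le\varepsilon\le\frac12$.*

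### Method

Two ideas come from [5]. We perturb the inverse map at random in the places where the martingale differences of $f$ are large. We also make the random choices hierarchically, a device that [5] traces to Kashin.

The obstacle to a Lipschitz map is that perturbations made at different scales add up at the same point. We avoid this by allotting to each relevant interval a nonnegative function, with all these functions summing to at most $1$. They are chosen so that all coarser perturbations together affect a given interval through a single real parameter. We can then choose the perturbations from fine scales to coarse scales, with a union bound over that parameter.

This gives a cancellation of size $1/m$ at the cost of a perturbation of $C^1$ size $1/m$. Composing such maps for rapidly increasing $m$ gives the diffeomorphism.

### Conventions and tools

Circle maps are identified with their lifts to $\mathbb R$. In Sections 2–4, $f$ may take values in a separable complex Hilbert space with norm $|\cdot|$.

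We use McDiarmid's inequality [8]. If $Y$ is a real function of independent random variables, and changing the $i$th variable changes $Y$ by at most $d_i$, then
$$\mathbb P(Y\ge\mathbb EY+s)\le\exp\Big(-2s^2\Big/\sum_i d_i^2\Big).$$
We also use Lebesgue's bounds $\|S_nF\|_\infty\le C\|F\|_\infty\log n$ and $\|F-S_nF\|_\infty\le C\omega(F,1/n)\log n$ for $n\ge2$.

Every modulus of continuity satisfies $\sigma(at)\le(1+a)\sigma(t)$. Hence
$$\sigma(1/N)\min(1,N\delta)\le2\sigma(\delta).\tag{3}$$
If $c_k\ge0$ is nonincreasing, $X\ge2$ and $A\ge1$, then
$$\sum_{k\le X^A}\frac{c_k}k\le CA\sum_{k\le X}\frac{c_k}k.\tag{4}$$
Indeed, the terms with $k>X$ contribute at most $c_{\lfloor X\rfloor}(1+A\log X)$, and the sum on the right is at least $c_{\lfloor X\rfloor}\log X$.

## 2. The basic perturbation

Given an integer $B\ge2$, let $\mathcal D_j$ be the family of intervals $[kB^{-j},(k+1)B^{-j})\subset[0,1)$, and let $\mathcal D=\bigcup_{j\ge0}\mathcal D_j$. The *children* of $J\in\mathcal D_j$ are the $B$ intervals of $\mathcal D_{j+1}$ contained in $J$.

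Part (i) of the next lemma is a fractional form of the standard fact that Carleson families are sparse (see [7]). Part (ii) is the additional property that we need.

**Lemma 5.** *Let $\mathcal S\subset\mathcal D$ be finite, and suppose that $\sum_{R\in\mathcal S,\,R\subseteq J}|R|\le K|J|$ for all $J\in\mathcal D$. There are step functions $\rho_R\ge0$, $R\in\mathcal S$, with the following properties.*

*(i) $\rho_R$ vanishes outside $R$, $\int\rho_R=|R|/K$, and $\sum_R\rho_R\le1$.*

*(ii) For $J\in\mathcal D$, put $w_J=\mathbf 1_J\big(1-\sum_{R\subsetneq J}\rho_R\big)$. For any coefficients $a_R\in[-1,1]$ there is $\tau\in[-1,1]$ such that*
$$\sum_{R\supseteq J}a_R\rho_R=\tau w_J\quad\text{on }J.$$

*Proof.* Define the $\rho_R$ in order of increasing length. Suppose that the functions defined before $\rho_R$ have sum at most $1$. Then $w_R\ge0$, and
$$\int w_R=|R|-\frac1K\sum_{R'\in\mathcal S,\ R'\subsetneq R}|R'|\ge|R|-\frac{K-1}K|R|=\frac{|R|}K.$$
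Put $\rho_R=\theta_Rw_R$, where $\theta_R\in(0,1]$ is chosen to make the integral $|R|/K$. Every earlier interval that meets $R$ lies strictly inside $R$, so the sum is still at most $1$. This proves (i).

Let $R_1\subsetneq R_2\subsetneq\cdots$ be the members of $\mathcal S$ that contain $J$. On $J$ we have $w_{R_i}=w_J-\sum_{l<i}\rho_{R_l}$. By induction,
$$\rho_{R_i}=\theta_{R_i}\prod_{l<i}(1-\theta_{R_l})\,w_J\quad\text{on }J.$$
These coefficients of $w_J$ are nonnegative and have sum at most $1$, which proves (ii). ∎

**Proposition 6.** *There is an absolute constant $m_0$ with the following property. Let $m\ge m_0$ be an integer, let $N\ge1$, and let $f$ be measurable on $\mathbb T$ with $|f|\le1$. There is a smooth increasing diffeomorphism $h$ with*
$$h(0)=0,\qquad|\log h'|\le 2/m,\qquad|(\log h')'|\le CN/m,$$
*such that for every interval $I$ with $|I|\le1$ and every real $\lambda$ with $0<|\lambda|\le N$,*
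$$\Big|\int_If(h(t))\,e(\lambda t)\,dt\Big|\le C\Big(\frac{|I|}m+\frac{m^{14}}{|\lambda|}\Big).\tag{5}$$

*Proof.* **Step 1: active intervals.** Take $B=m^5$, and choose $d$ with $B^d\ge N$. Let $E_jf$ be obtained by averaging $f$ over each interval of $\mathcal D_j$. Call $J\in\mathcal D_j$, $0\le j\le d$, *active* if
$$\int_J|E_{j+3}f-E_jf|^2>|J|/m^2.$$
For $Q\in\mathcal D_i$, orthogonality of martingale differences gives
$$\sum_{j\ge i}\int_Q|E_{j+3}f-E_jf|^2\le3|Q|.$$
So the active intervals contained in $Q$ have total length at most $3m^2|Q|$.

Let $\mathcal S$ be the family of all children of active intervals. The members of $\mathcal S$ contained in $Q$ have total length at most $(3m^2+1)|Q|$. Fix the functions $\rho_R$ given by Lemma 5 with $K=4m^2$.

**Step 2: the form of the perturbation.** Divide each active interval $J$ into $m^4$ *blocks*, each consisting of $m$ consecutive children. For a block $G$ with first child $R$ and last child $R'$, put
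$$b_G=(\rho_R-\rho_{R'})/m.$$
This function is supported in $G$ and has integral zero. Its primitive $x\mapsto\int_0^xb_G$ vanishes outside $G$. On the $m-2$ middle children of $G$, the primitive equals the constant
$$\eta_J=\frac{|J|}{BKm}=\frac{|J|}{4m^8}.$$

For numbers $\xi_G\in[-1,1]$ to be chosen, put
$$u=\sum_G\xi_Gb_G,\qquad\varphi(x)=x+\int_0^xu,$$
where the sum is over all blocks of all active intervals and $u$ is extended periodically. Each $\rho_R$ occurs in at most one $b_G$, so $|u|\le1/m$. Also $\varphi(x+1)=\varphi(x)+1$.

We shall choose the $\xi_G$ so that, for all $J\in\mathcal D_j$ with $0\le j\le d$,
$$\Big|\int_Jf\,e(\lambda\varphi)\Big|\le\frac{C|J|}m\qquad\text{whenever }m^9\le|\lambda||J|\le m^{14}.\tag{6}$$

**Step 3: intervals that are not active.** For such $J$, (6) holds for every choice of the $\xi_G$. Write
$$f=(f-E_{j+3}f)+(E_{j+3}f-E_jf)+E_jf.$$

The first term is bounded by $2$ and has mean zero on each interval of $\mathcal D_{j+3}$. On such an interval, $e(\lambda\varphi)$ oscillates by at most $4\pi|\lambda||J|B^{-3}\le4\pi/m$. So this term contributes at most $C|J|/m$.

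The second term contributes at most $|J|/m$, by the Cauchy–Schwarz inequality.

The third term is a constant of norm at most $1$ on $J$, and
$$\Big|\int_Je(\lambda\varphi)\Big|\le\Big|\int_Je(\lambda\varphi)\varphi'\Big|+\frac{|J|}m\le\frac1{\pi|\lambda|}+\frac{|J|}m\le\frac{2|J|}m.$$

**Step 4: choosing the coefficients.** We treat the active intervals in order of increasing length. Let $J$ be active, with left endpoint $x_J$. Suppose that the coefficients have been chosen for the blocks of all active intervals strictly inside $J$, and let $u_J$ be the sum of the corresponding terms $\xi_Gb_G$.

Whatever choices are made later, Lemma 5(ii) shows that on $J$,
$$u=u_J+\sum_{G\text{ a block of }J}\xi_Gb_G+\frac\tau m w_J\tag{7}$$
for some $\tau\in[-1,1]$. Denote the right side by $u^\tau$. It is bounded by $1/m$ for every $\tau\in[-1,1]$. Put
$$\Phi_\tau(x)=x-x_J+\int_{x_J}^xu^\tau,\qquad F(\lambda,\tau)=\int_Jf\,e(\lambda\Phi_\tau).$$
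It suffices to choose the $m^4$ coefficients in (7) so that $|F(\lambda,\tau)|\le C|J|/m$ for *all* $\tau\in[-1,1]$ and all $\lambda$ in the range (6).

Choose these coefficients independently and uniformly in $[-1,1]$. Fix $\lambda$ and $\tau$, and write
$$F=\sum_GZ_G,\qquad Z_G=\int_Gf\,e(\lambda\Phi_\tau).$$
By Step 2, the restriction of $\Phi_\tau$ to $G$ depends on $\xi_G$ and on no other random coefficient. So the $Z_G$ are independent, and $|Z_G|\le|G|=|J|/m^4$.

On the middle children of $G$, $\Phi_\tau$ is a nonrandom function plus $\eta_J\xi_G$. Moreover,
$$|\mathbb E\,e(\lambda\eta_J\xi_G)|\le\frac1{2\pi|\lambda|\eta_J}\le\frac1m.$$
The two remaining children have total length $2|G|/m$. Hence $|\mathbb EZ_G|\le3|G|/m$, and so $|\mathbb EF|\le3|J|/m$.

Let $Y=|F-\mathbb EF|$. By independence, $\mathbb EY\le\big(\sum_G\mathbb E|Z_G|^2\big)^{1/2}\le|J|/m^2$. Changing one coefficient changes $Y$ by at most $2|J|/m^4$. McDiarmid's inequality with $s=|J|/m$ gives
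$$\mathbb P\big(|F(\lambda,\tau)|>5|J|/m\big)\le e^{-m^2/2}.$$

Apply this to all admissible pairs $(\lambda,\tau)$ with $\lambda|J|\in m^{-1}\mathbb Z$ and $\tau\in m^{-14}\mathbb Z$. There are at most $6m^{29}$ such pairs, and $6m^{29}e^{-m^2/2}<1$ for $m\ge m_0$. So some choice of coefficients gives $|F|\le5|J|/m$ at all of them. Since
$$|\partial_\lambda F|\le4\pi|J|^2,\qquad|\partial_\tau F|\le2\pi m^{13}|J|,$$
this choice gives $|F|\le(5+6\pi)|J|/m$ for all admissible $(\lambda,\tau)$. This completes the inductive step and proves (6).

**Step 5: arbitrary intervals and smoothing.** Let $|I|\le1$ and $0<|\lambda|\le N$. We claim that
$$\Big|\int_If\,e(\lambda\varphi)\Big|\le C\Big(\frac{|I|}m+\frac{m^{14}}{|\lambda|}\Big).\tag{8}$$
This is trivial if $|\lambda|<m^9$. Otherwise, choose $j\in[0,d]$ with $m^9\le|\lambda|B^{-j}<m^{14}$. The interval $I$ is a disjoint union of integer translates of intervals from $\mathcal D_j$ and at most two pieces of length at most $B^{-j}\le m^{14}/|\lambda|$. Estimate (6) is unchanged by integer translation, so (8) follows.

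Now convolve $\varphi(x)-x$ with $N\chi(Nx)$, where $\chi$ is a fixed smooth probability density supported in $[-1,1]$. This gives a smooth circle map $\tilde\varphi$ with
$$|\tilde\varphi-\varphi|\le\frac1{mN},\qquad|\tilde\varphi'-1|\le\frac1m,\qquad|\tilde\varphi''|\le\frac{CN}m.$$
Since $|\lambda|\le N$, estimate (8) holds for $\tilde\varphi$ with a larger constant. It remains true after we subtract a constant to make $\tilde\varphi(0)=0$.

Put $h=\tilde\varphi^{-1}$. The stated bounds on $\log h'$ hold, and
$$\int_If(h(t))e(\lambda t)\,dt=\int_{h(I)}f\,e(\lambda\tilde\varphi)\,\tilde\varphi'.$$
Since $|h(I)|\le\min(1,2|I|)$ and $|\tilde\varphi'-1|\le1/m$, this gives (5). ∎

## 3. Iteration

Put $\gamma=1/240$.

**Proposition 7.** *Let $\sigma$ and $\varepsilon$ be as in Theorem 2, and let $f$ be measurable with $|f|\le1$. There is a $C^1$ diffeomorphism $h$ satisfying (2) and $h(0)=0$ such that $g=f\circ h$ obeys*
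$$\Big|\frac1{|I|}\int_Ig(t)e(\lambda t)\,dt\Big|\le\frac{C\,(|\lambda||I|)^{-\gamma}}{\big(\varepsilon\sigma(1/|\lambda|)\big)^2}\tag{9}$$
*for all real $|\lambda|\ge1$ and all intervals with $0<|I|\le1$.*

*Proof.* Let $m_1=\lceil A\varepsilon^{-2}\rceil$, where $A$ is a large absolute constant, and let $m_{k+1}=m_k^{16}$. Choose $N_k\ge1$ with $\sigma(1/N_k)=m_k^{-1/2}$. Put $g_0=f$ and $g_k=g_{k-1}\circ h_k$, where $h_k$ is given by Proposition 6 for the data $g_{k-1},m_k,N_k$.

For $0\le k\le l$, put $H_{k,l}=h_{k+1}\circ\cdots\circ h_l$, with $H_{l,l}$ the identity. Then
$$\log H_{k,l}'=\sum_{i=k+1}^l(\log h_i')\circ H_{i,l}.$$
Thus $|\log H_{k,l}'|\le4/m_{k+1}$. In particular, all these maps are $2$-Lipschitz. By (3),
$$\omega(\log H_{k,l}',\delta)\le C\sum_i\frac{\min(1,N_i\delta)}{m_i}\le C\sigma(\delta)\sum_im_i^{-1/2}\le Cm_1^{-1/2}\sigma(\delta).$$

By the Arzelà–Ascoli theorem and a diagonal argument, there is a sequence of $l$ along which, for every $k$, $H_{k,l}$ converges in $C^1$ to a diffeomorphism $H_k$. Put $h=H_0$. If $A$ is large enough, $h$ satisfies (2). Also
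$$g=g_k\circ H_k,\qquad|H_k'-1|\le Cm_k^{-16}.$$

We next show that the later perturbations preserve the cancellation obtained at stage $k$. Let $|\lambda|\le N_k$, and let $I=[a,b]$ satisfy $|I|\le1$ and $m_k^{15}\le|\lambda||I|\le2m_k^{15}$. For $t\in I$,
$$|\lambda(H_k(t)-H_k(a))-\lambda(t-a)|\le C/m_k.$$
Substituting $s=H_k(t)$ and using (5), we obtain
$$\Big|\int_Ig(t)e(\lambda t)\,dt\Big|\le\Big|\int_{H_k(I)}g_k(s)e(\lambda s)\,ds\Big|+\frac{C|I|}{m_k}\le\frac{C|I|}{m_k}.\tag{10}$$
By subdividing, the final bound in (10) holds whenever $|I|\le1$, $|\lambda|\le N_k$ and $|\lambda||I|\ge m_k^{15}$.

To deduce (9), put $X=|\lambda||I|$. If $X<m_1^{15}$, then $X^\gamma\le m_1\le C\varepsilon^{-2}$, and (9) follows from $|g|\le1$.

Otherwise, choose $k$ with $m_k^{15}\le X<m_{k+1}^{15}=m_k^{240}$, so that $X^\gamma<m_k$. If $|\lambda|\le N_k$, then (10) gives (9). If $|\lambda|>N_k$, then $\sigma(1/|\lambda|)^{-2}\ge m_k>X^\gamma$, and (9) again follows from $|g|\le1$. ∎

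## 4. Proofs of the positive results

Fix $n\ge1$ and put $\lambda=n+\frac12$. The Dirichlet kernel is
$$D_n(t)=W(t)\sin2\pi\lambda t,\qquad W(t)=\frac1{\sin\pi t}.$$
We have $|D_n|\le2\lambda$. On $(0,\frac12]$ we have $W(t)\le1/(2t)$ and $|W'(t)|\le1/t^2$. For any constant $z$,
$$S_ng(x)-z=\int_{-1/2}^{1/2}(g(x+t)-z)D_n(t)\,dt.$$
We split this integral at $|t|=L/\lambda$. In the next two proofs we treat $t>0$, since $t<0$ is symmetric.

**Lemma 8.** *Let $|g|\le1$ and $M\ge1$. Suppose that $\big|\int_Ig(t)e(\pm\lambda t)\,dt\big|\le M(\lambda|I|)^{-\gamma}|I|$ whenever $0<|I|\le1$. Then for all $x$, all $|z|\le1$ and all $L\ge1$,*
$$\Big|\int_{L/\lambda\le|t|\le1/2}(g(x+t)-z)D_n(t)\,dt\Big|\le CML^{-\gamma}.$$

*Proof.* Put $P(t)=\int_0^t(g(x+s)-z)\sin2\pi\lambda s\,ds$. For $1/\lambda\le t\le\frac12$,
$$|P(t)|\le M(\lambda t)^{-\gamma}t+1/\lambda\le2M(\lambda t)^{-\gamma}t.$$
Integrate $P'W$ by parts. The boundary terms contribute at most $2ML^{-\gamma}$. The remaining integral is at most
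$$2M\int_{L/\lambda}^\infty(\lambda t)^{-\gamma}\,\frac{dt}t=\frac{2M}\gamma L^{-\gamma}.\qquad ∎$$

The next lemma is a local form of the estimate used in [2, 3].

**Lemma 9.** *Let $g$ be continuous, let $L\ge1$ be an integer, and put $c_k=\min\{\omega(g,1/n),\,k^{-1/p}v_p(k,g)\}$. Then $(c_k)$ is nonincreasing, and*
$$\Big|\int_{|t|\le\min(L/\lambda,\,1/2)}(g(x+t)-g(x))D_n(t)\,dt\Big|\le C\sum_{k\le L}\frac{c_k}k.$$

*Proof.* Discarding the smallest of $k+1$ increments shows that $v_p(k,g)^p/k$ is nonincreasing. So $(c_k)$ is nonincreasing.

Put $G(t)=g(x+t)-g(x)$. By Hölder's inequality, the absolute increments of $G$ over any $k$ nonoverlapping subintervals of $[0,\frac12]$, each of length at most $1/\lambda$, have sum at most $kc_k$. In particular, $|G(t)|\le kc_k$ for $0\le t\le\min(k/\lambda,\frac12)$. It follows that $|GD_n|\le3\lambda c_1$ on $[0,\frac12]$.

Cut the range of integration at the points $k/\lambda$. The first piece and a possibly incomplete last piece contribute at most $6c_1$. Every other piece is $[k/\lambda,(k+1)/\lambda]$ with $1\le k<L$, and it contributes
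$$\int_0^{1/(2\lambda)}\big[G(t_k)W(t_k)-G(t_k')W(t_k')\big]\sin2\pi\lambda s\,ds,$$
where $t_k=s+k/\lambda$ and $t_k'=t_k+1/(2\lambda)$.

Put $d_k=|G(t_k)-G(t_k')|$. The bracket has norm at most
$$\frac{\lambda d_k}{2k}+(k+1)c_{k+1}\frac{\lambda}{2k^2}\le\lambda\,\frac{d_k+c_k}k.$$
For each $s$ we have $d_1+\dots+d_k\le kc_k$. Summation by parts then gives $\sum_kd_k/k\le c_1+\sum_{k\le L}c_k/k$, and the lemma follows. ∎

**Proof of Theorem 2.** We may assume $\|f\|_\infty=1$. Take $h$ from Proposition 7 and put $g=f\circ h$. Then
$$\omega(g,1/n)\le2\omega(f,1/n),\qquad v_p(k,g)=v_p(k,f).$$
Since $\sigma(1/n)\le2\sigma(1/\lambda)$, Lemma 8 applies with $M=C\kappa_n^{-2}$ and $z=g(x)$. Take $L=\lfloor\kappa_n^{-3/\gamma}\rfloor$. Lemma 8 bounds the outer part of the integral by $C\kappa_n$. Lemma 9 and (4) bound the inner part by $C\sum_{k\le1/\kappa_n}c_k/k$. ∎

**Proof of Theorem 1.** Subtract $f(0)$, so that $\|f\|_\infty\le1$, and apply Theorem 2 with $\sigma=\omega(f,\cdot)$. ∎

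**Proof of Theorem 3(a).** Apply Theorem 2. For large $n$ we have $1/\kappa_n\le\sigma(1/n)^{-2}$. The sequence $\nu(k)k^{-1/p}$ is nonincreasing because $\nu^p$ is concave. So (4) shows that the error is $O(\Lambda_n+\kappa_n)$, which tends to $0$. ∎

**Proof of Theorem 4(a).** Assume $|f|\le1$. For $r=1,2,\dots$, let $h_r$ be given by Proposition 7 with $\sigma_r(\delta)=\min(1,r\delta)$. A subsequence converges uniformly to a bi-Lipschitz homeomorphism $h$ with $\|h'-1\|_\infty\le\varepsilon$.

Along this subsequence, $f\circ h_r\to g=f\circ h$ in $L^1$. This is clear for continuous $f$. It follows in general by density, because composition with any of these maps has norm at most $2$ on $L^1$.

Since $\sigma_r(1/\lambda)=1$ for $r\ge\lambda$, we may pass to the limit in (9). Thus $g$ satisfies the hypothesis of Lemma 8 with $M=C\varepsilon^{-2}$ for every $n\ge1$. Taking $z=0$ and $L=\varepsilon^{-2/\gamma}$ gives
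$$|S_ng(x)|\le C+\int_{|t|\le\min(L/\lambda,\,1/2)}|D_n|\le C\log(1/\varepsilon).$$

If $x$ is a Lebesgue point of $g$, take $z=g(x)$. For fixed $L$, the inner part of the integral is at most $2\lambda\int_{|t|\le L/\lambda}|g(x+t)-g(x)|\,dt$, which tends to $0$. Hence
$$\limsup_{n\to\infty}|S_ng(x)-g(x)|\le C\varepsilon^{-2}L^{-\gamma}.$$
Now let $L\to\infty$. ∎

## 5. Proof of Theorem 3(b)

As in [3, 4], the counterexample is a sum of wave trains. We make each train short enough that a map with $h'\in H^\sigma$ cannot destroy its resonance with the Dirichlet kernel.

Suppose that $\Lambda_n\ge\alpha>0$ for all $n$ in an infinite set $\mathcal N$. We may assume $\sigma(1/n)\le\frac14$ on $\mathcal N$. Subadditivity gives $\sigma(1/n)\ge1/n$, so $\Lambda_n\le\omega(1/n)(1+\log n)$. Hence $n\omega(1/n)\to\infty$ along $\mathcal N$. Also $\nu$ is unbounded, since otherwise $\Lambda_n\to0$ by dominated convergence.

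**One wave train.** For $n\in\mathcal N$, put
$$L=L(n)=\lfloor\sigma(1/n)^{-1/2}\rfloor\le\sqrt n,$$
$$\mu(k)=\min\{k\,\omega(1/n)^p,\ \nu(k)^p\},\qquad b_k=(\mu(k)-\mu(k-1))^{1/p}.$$
Since $\mu$ is concave, $\omega(1/n)\ge b_1\ge b_2\ge\cdots\ge0$.

For $i\le k$ we have $b_i\le(\mu(k)/i)^{1/p}$. Inserting this in $\mu(k)=\sum_{i\le k}b_i\,b_i^{p-1}$ gives $\mu(k)^{1/p}\le\sum_{i\le k}b_i\,i^{1/p-1}$. Therefore
$$\sum_{k\le L}\frac1k\Big(\frac{\mu(k)}k\Big)^{1/p}\le\sum_{i\le L}b_i\,i^{1/p-1}\sum_{k\ge i}k^{-1-1/p}\le(p+1)\sum_{i\le L}\frac{b_i}i.$$
By (4), the left side is at least $c\Lambda_n$. So there is $\beta>0$, independent of $n\in\mathcal N$, with
$$\sum_{k\le L}\frac{b_k}k\ge\beta.\tag{11}$$

Define a periodic function $\psi_n$ by
$$\psi_n(x)=b_k\sin2\pi nx\quad\text{on the cell }\Big[\frac{k-1}n,\frac kn\Big],\quad1\le k\le L,$$
and $\psi_n=0$ on the other cells of $[0,1]$. It is bounded by $\omega(1/n)$ and has Lipschitz constant at most $2\pi n\omega(1/n)$. Moreover,
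$$v_p(r,\psi_n)\le8\min\{\nu(r),\ \nu(L),\ r^{1/p}\omega(1/n)\}.\tag{12}$$

To see (12), note that $\psi_n$ vanishes at the endpoints of all cells. So its increment over an arc is a sum of at most two increments over subarcs, each contained in one cell. For $r$ nonoverlapping arcs, at most $2r$ cells are involved. The total variation on the $k$th cell is $4b_k$ for $k\le L$. Hence
$$v_p(r,\psi_n)^p\le2^{p-1}4^p\mu(\min(2r,L))\le8^p\mu(\min(r,L)).$$

**The function.** Choose points $x_j$ such that every arc contains $x_j$ for infinitely many $j$. Choose $n_j\in\mathcal N$ increasing so fast that, with $\omega_j=\omega(1/n_j)$ and $L_j=L(n_j)$,
$$\omega_{j+1}\le\tfrac12\omega_j,\qquad n_{j+1}\omega_{j+1}\ge2n_j\omega_j,\qquad\nu(L_{j+1})\ge2\nu(L_j),\tag{13}$$
$$n_j\omega_{j+1}\le2^{-j},\qquad n_j\omega_j\,\frac{\log n_{j+1}}{n_{j+1}}\le2^{-j}.\tag{14}$$
Put $f_j(x)=\psi_{n_j}(x-x_j)$ and $f=\sum_{j\ge1}f_j$.

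By (13) and (3),
$$\omega(f,\delta)\le C\sum_j\omega_j\min(1,n_j\delta)\le C\max_j\omega_j\min(1,n_j\delta)\le C\omega(\delta).$$
Given $r$, let $j$ be the least index with $L_j\ge r$. By (12)–(14),
$$v_p(r,f)\le8\sum_{i<j}\nu(L_i)+8\nu(r)+8r^{1/p}\sum_{i>j}\omega_i\le24\nu(r)+8.$$
Thus $f\in H^\omega\cap V_p[\nu]$.

**Failure of uniform convergence.** Let $h\in C^1$ be a homeomorphism with $h'\in H^\sigma$. Replacing $h(t)$ by $h(-t)$ if necessary, we may assume that $h$ is increasing. For the rest of this section, constants may depend on $h$.

There is a closed arc on which $h'\ge c$. For infinitely many $j$, the point $t_j=h^{-1}(x_j)$ lies in this arc. Consider large $j$ of this kind, and put
$$q=\lfloor n_jh'(t_j)\rfloor,\qquad\lambda=q+\tfrac12,\qquad T_jF=S_qF(t_j)-F(t_j).$$
Write $n=n_j$ and $L=L_j$. Note that $cn\le\lambda\le Cn$.

For $|t|\le\frac12$, the function $f_j(h(t_j+t))$ vanishes outside an interval $[0,T]$ with $L/\lambda\le T\le CL/n$. For $0\le t\le T$,
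$$\Big|h(t_j+t)-x_j-\frac{\lambda t}n\Big|\le Ct\sigma(T)+\frac t{2n}\le CtL\sigma(1/n).$$
So replacing $f_j(h(t_j+t))$ by $\psi_n(\lambda t/n)$ on $[0,T]$ changes its integral against $D_q$ by at most
$$\int_0^T2\pi n\omega_j\cdot CtL\sigma(1/n)\,\frac{dt}{2t}\le C\omega_jL^2\sigma(1/n)\le C\omega_j.$$
Since $f_j(x_j)=0$, we obtain from (11)
$$T_j(f_j\circ h)\ge\sum_{k\le L}b_k\int_{(k-1)/\lambda}^{k/\lambda}\frac{\sin^22\pi\lambda t}{\sin\pi t}\,dt-C\omega_j\ge\frac\beta{2\pi}-C\omega_j.$$

The function $\sum_{i<j}f_i\circ h$ has Lipschitz constant at most $Cn_{j-1}\omega_{j-1}$. The function $\sum_{i>j}f_i\circ h$ is bounded by $2\omega_{j+1}$. By Lebesgue's bounds and (14), their combined contribution to $T_j(f\circ h)$ has absolute value at most
$$Cn_{j-1}\omega_{j-1}\frac{\log n_j}{n_j}+C\omega_{j+1}\log n_j\longrightarrow0.$$
Hence $\limsup_{q\to\infty}\|S_q(f\circ h)-f\circ h\|_\infty\ge\beta/(2\pi)$. ∎

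## 6. Proof of Theorem 4(b)

Let $\zeta(y)=\sin2\pi y$ for $y\ge0$, and $\zeta(y)=0$ for $y<0$.

**Lemma 10.** *Let $L\ge4$, let $q$ be an integer with $\lambda=q+\frac12\ge2L$, and let $|g|\le1$. Suppose that*
$$|g(x+t)-\zeta(\lambda t)|\le\lambda|t|/L\qquad\text{for }|t|\le L/\lambda.$$
*Then $\sup_n|S_ng(x)|\ge c\log L-C$.*

*Proof.* Put $M=\lceil\lambda/L\rceil$, so that $M\le2\lambda/L\le q$. Consider the convex combination of Dirichlet kernels
$$\sum_{|l|<M}\frac1M\Big(1-\frac{|l|}M\Big)D_{q+l}(t)=D_q(t)\Phi(t),\qquad\Phi(t)=\Big(\frac{\sin\pi Mt}{M\sin\pi t}\Big)^2.$$
Integrate $g(x+t)$ against this kernel over $|t|\le\frac12$.

Since $\Phi(t)\le\min\{1,(2Mt)^{-2}\}$, the range $|t|\ge L/\lambda$ contributes at most $C$ in absolute value. On $|t|\le L/\lambda$, replacing $g(x+t)$ by $\zeta(\lambda t)$ changes the integral by at most $1$. The resulting integrand is nonnegative, and $\Phi\ge4/\pi^2$ on $[0,L/(4\lambda)]$. So its integral is at least
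$$c\int_0^{L/4}\frac{\sin^22\pi y}y\,dy\ge c\log L-C.\qquad ∎$$

Define $f(x)=\sin\big(2\pi4^j(x-2^{-j})\big)$ on $[2^{-j},\frac32\,2^{-j}]$ for each $j\ge1$, and $f=0$ elsewhere in $[0,1)$. Then
$$f(2^{-j}+s)=\zeta(4^js)\qquad\text{for }|s|\le2^{-j-2}.$$

Let $h$ be increasing and bi-Lipschitz, let $g=f\circ h$, and put $t_j=h^{-1}(2^{-j})$. Fix $L\ge4$. Given numbers $d_j$ bounded away from $0$ and $\infty$, put $\lambda_j=\lfloor4^jd_j\rfloor+\frac12$. Suppose that
$$|h(t_j+t)-2^{-j}-d_jt|\le\delta_j|t|\qquad\text{for }|t|\le L/\lambda_j.$$
Since $\zeta$ is $2\pi$-Lipschitz, for large $j$ and the same $t$ we have
$$|g(t_j+t)-\zeta(\lambda_jt)|\le2\pi(4^j\delta_j+1)|t|.$$

If $\|h'-1\|_\infty\le\varepsilon\le1/80$, take $d_j=1$, $\delta_j=\varepsilon$ and $L=1/(20\varepsilon)$. Lemma 10 applies for large $j$ and gives the lower bound $c\log(1/\varepsilon)-C$. For $\varepsilon>1/80$, that bound is trivial once $C$ is large enough.

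If $h$ is a $C^1$ diffeomorphism, we may again assume that it is increasing. Take $d_j=h'(t_j)$. For every fixed $L$, uniform continuity of $h'$ allows $\delta_j\to0$. So Lemma 10 applies for every $L\ge4$, and $\sup_n\|S_ng\|_\infty=\infty$. ∎
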